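\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\Mi}{M^{\mathrm{int}}}
\newcommand{\Ni}{N^{\mathrm{int}}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Inverse problems for polyharmonic operators]{Inverse boundary problems for polyharmonic operators on arbitrary Riemannian manifolds with local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
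We prove that a bounded first order perturbation of the biharmonic operator, or of any higher power of the Laplacian, on an arbitrary compact connected Riemannian manifold of dimension $n\ge3$ is determined by the Cauchy data on any nonempty open subset of the boundary. No product structure and no injectivity of a ray transform are assumed. The proof also gives uniqueness from local data for Schr\"odinger operators with bounded complex potentials.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge 3$ with smooth boundary, and let $\Gamma\subset\p M$ be nonempty and open. Given an integer $m\ge1$, a complex vector field $X\in L^\infty(M,TM)$ and a function $q\in L^\infty(M,\C)$, we set
\[
L_{X,q}=(-\Delta_g)^m+X+q .
\]
The main case is $m=2$, the perturbed biharmonic operator. A solution $u\in H^{2m-1}(\Mi)$ of $L_{X,q}u=0$ has the traces $\gamma u=(\gamma_0u,\dots,\gamma_{2m-1}u)$, where
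\[
\gamma_{2k}u=(\Delta_g^ku)|_{\p M},\qquad \gamma_{2k+1}u=\p_\nu(\Delta_g^ku)|_{\p M},
\]
and $\nu$ is the outer unit normal. The last trace is defined in $H^{-1/2}(\p M)$ by Green's formula, since $\Delta_g^{m-1}u\in H^1$ and $\Delta_g^mu\in L^2$. Let $\mathcal Bu$ denote either the Navier data $(\gamma_0u,\gamma_2u,\dots,\gamma_{2m-2}u)$ or the Dirichlet data $(\gamma_0u,\gamma_1u,\dots,\gamma_{m-1}u)$, the choice being fixed throughout. The set of local Cauchy data is
\[
\mathcal C^\Gamma_{X,q}=\{(\gamma u)|_\Gamma:\ u\in H^{2m-1}(\Mi),\ L_{X,q}u=0,\ \supp(\mathcal Bu)\subset\Gamma\}.
\]
For $m=2$ this corresponds to a plate which is hinged, or clamped, along the inaccessible part of its boundary. For $\Gamma=\p M$ it is the full set of Cauchy data. We ask whether $\mathcal C^\Gamma_{X,q}$ determines $X$ and $q$, the metric being known.

For Euclidean domains, $m\ge2$ and full data, uniqueness is due to Krupchyk, Lassas and Uhlmann \cite{KLU14}. In that setting it has been extended to rough coefficients \cite{AI,BrG} and to second order perturbations \cite{BG}. Partial data were treated in \cite{KLU12,Yang,BK}, under geometric conditions on the measured or on the inaccessible part of the boundary.

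On manifolds, the problem has been studied by the method of limiting Carleman weights of \cite{DKSU,DKLS}. It requires $(M,g)$ to be conformally transversally anisotropic (CTA), that is, conformal to a subdomain of a product $\R\times M_0$. Assylbekov and Yang \cite{AY} proved uniqueness when $M_0$ is simple. Yan \cite{Yan} proved it for $m=2$ when the geodesic $X$-ray transform on $M_0$ is injective on functions and, up to the natural kernel, on $1$-forms. In her theorem $\Gamma=\p M$, the coefficients are continuous, and the two potentials are assumed to agree on $\p M$.

For second order operators with smooth coefficients, the CTA condition has been removed in recent preprints. OpenAI \cite{OA1,OA2} recover a smooth metric, and a smooth metric together with a smooth unitary connection of rank two, from one boundary patch. Chen, Jiang, Liu and Tao \cite{CJLT} recover a smooth real potential on any given manifold from the full Dirichlet-to-Neumann map. These theorems do not apply to $L_{X,q}$ with $m\ge 2$, even if $X$ and $q$ are smooth. Written as a second order system, this operator has a nilpotent first order coefficient and a non-Hermitian matrix potential.

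Our main result has no assumption on the geometry of $M$ or of $\Gamma$.

\begin{thm}\label{thm_main}
Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge3$ with smooth boundary, let $\Gamma\subset\p M$ be nonempty and open, and let $m\ge2$. Let $X^{(1)},X^{(2)}\in L^\infty(M,TM)$ be complex vector fields and let $q^{(1)},q^{(2)}\in L^\infty(M,\C)$. If $\mathcal C^\Gamma_{X^{(1)},q^{(1)}}=\mathcal C^\Gamma_{X^{(2)},q^{(2)}}$, then $X^{(1)}=X^{(2)}$ and $q^{(1)}=q^{(2)}$ almost everywhere in $M$.
\end{thm}

When $m=1$, gauge invariance prevents the recovery of $X$. For potentials, the same proof gives the following.

\begin{thm}\label{thm_schr}
Let $(M,g)$ and $\Gamma$ be as in Theorem \ref{thm_main}, let $m=1$, and let $q^{(1)},q^{(2)}\in L^\infty(M,\C)$. If $\mathcal C^\Gamma_{0,q^{(1)}}=\mathcal C^\Gamma_{0,q^{(2)}}$, then $q^{(1)}=q^{(2)}$ almost everywhere in $M$.
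\end{thm}

\begin{rem}
The case $m=2$, $\Gamma=\p M$ of Theorem \ref{thm_main} already contains the main theorem of \cite{Yan}. It removes the CTA condition, the hypothesis on the $X$-ray transform, the continuity of the coefficients and the boundary condition on the potentials. As far as we know, the result for arbitrary $\Gamma$ is new even for smooth coefficients on Euclidean domains.
\end{rem}

\begin{rem}
Theorem \ref{thm_schr} extends \cite[Theorem 1.1]{CJLT} from smooth real potentials and full data to bounded complex potentials and local data. In both of our theorems zero may be an eigenvalue of the boundary value problem.
\end{rem}

We now outline the proof. Write $L_j=L_{X^{(j)},q^{(j)}}$. After enlarging $M$ across $\Gamma$, the coefficients and the Green kernels $G_1,G_2$ agree on an open set $W$, and we have to show that $W$ has no interior boundary point. Following \cite{OA1,CJLT}, we consider the mixed kernel $K(x,y)$ which equals $G_1$ for $y\in W$ and $G_2$ for $x\in W$. It solves the equation for $L_1$ in $x$ and the transposed equation for $L_2$ in $y$. We continue it to all $x\ne y$ near a point where a ball in $W$ touches $\p W$. The mixed kernel, this global scheme, and the two continuation devices in Propositions \ref{prop_cross} and \ref{prop_local} come from \cite{OA1,CJLT}. The first device is a form of the classical cross theorem, see \cite{Zeriahi}. We prove the versions that we need, and no result of those preprints is assumed.

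The main difficulty is the behavior of $K$ at the diagonal, and here we proceed differently. In \cite{OA1,CJLT} one bounds uniformly certain densities on shrinking spheres, for scalar equations with smooth coefficients which are solved by constants. We first prove only that $K$ grows polynomially. This follows from a Carleman estimate based on the ultrahyperbolic operator $\Delta_x-\Delta_y$ of a negatively curved conformal metric, and this estimate tolerates arbitrary bounded first order terms. We then lower the order of growth by showing that a leading singularity of $K-G_1$ would be a conformal Killing tensor vanishing on $W$. The triangular structure of the system associated with $L_j$ keeps $X^{(j)}$ out of the equation for this tensor, which is why there is no gauge when $m\ge2$. The pattern of a finite order statement in negative curvature, followed by the vanishing of conformal Killing tensors, is borrowed from tensor tomography, see \cite{GPSU}.

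Section \ref{sec_product} collects the facts on solutions and Green kernels that we need for bounded coefficients. In Section \ref{sec_cont} we continue the mixed kernel, and in Section \ref{sec_bound} we bound it near the diagonal. The theorems are proved in Section \ref{sec_proof}. The passage from Cauchy data to Green operators is carried out in Appendix \ref{sec_app}.

\section{Product solutions and Green kernels for operators with bounded coefficients}
\label{sec_product}

From now on either $m\ge2$, or $m=1$ and the vector fields in all the operators vanish. We fix bounded Borel representatives of the coefficients.

Let $(N,g)$ be a compact connected manifold with boundary, of dimension $n\ge 3$. Let $L=L_{X,q}$ have bounded coefficients on $N$, and let
\[
L^tu=(-\Delta_g)^mu-\div(uX)+qu
\]
be its transpose. Solutions of $Lu=0$ are taken in $H^{2m}_{\rm loc}$, and those of $L^tu=0$ in $L^2_{\rm loc}$. By the interior $L^p$ estimates for $\Delta_g^m$ and Sobolev embedding, they lie in $W^{2m,p}_{\rm loc}$ and in $W^{2m-1,p}_{\rm loc}$, respectively, for all $p<\infty$, with interior norms controlled by the $L^2$ norm. In particular, the square integrable solutions on an open set form a closed subspace of $L^2$. Rescaling a small ball $B(x,r)$ to unit size gives
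\begin{equation}\label{eq_interior}
|\nabla^ku(x)|\le Cr^{-k-n/2}\|u\|_{L^2(B(x,r))},
\end{equation}
for $k\le 2m-1$ in the first case and $k\le2m-2$ in the second. The constants in all interior estimates are uniform on compact subsets of $\Ni$.

Both equations reduce to second order systems, although $\div X$ is only a distribution.

\begin{prop}\label{prop_system}
Let $N_0$ be a relatively compact ball in a coordinate chart of $\Ni$. For each of the equations $Lu=0$ and $L^tu=0$ there are $V\in L^n(N_0)$ and a vector valued linear differential operator $\cJ$, whose first component is the identity, with the following property. If $u$ is a solution in an open subset of $N_0$, then $U=\cJ u$ satisfies
\begin{gather}
|\Delta_gU|\le C|\nabla U|+V|U|,\label{eq_system}\\
\|U\|_{W^{2,2n}(B(x,r/2))}\le Cr^{-C}\|u\|_{L^2(B(x,r))}.\label{eq_system_int}
\end{gather}
For $Lu=0$ one can take $U=((-\Delta_g)^ku)_{k=0}^{m-1}$ and $V$ constant, and then
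\begin{equation}\label{eq_system_scale}
|U(x)|+r|\nabla U(x)|\le Cr^{-n/2}\|U\|_{L^2(B(x,r))}.
\end{equation}
\end{prop}

\begin{proof}
Put $u_k=(-\Delta_g)^ku$. The equation $Lu=0$ is the system
\begin{equation}\label{eq_triangular}
\Delta_gu_k=-u_{k+1}\quad (k<m-1),\qquad \Delta_gu_{m-1}=Xu_0+qu_0 .
\end{equation}
Its coefficients are bounded, so the assertions follow from rescaled interior estimates. This also covers $L^t=L$ when $m=1$.

Let $m\ge2$ and $L^tu=0$. Let $\omega\in H^1_0(\Ni)$ solve $-\Delta_g\omega=\div X$. Then $\omega\in W^{1,p}_{\rm loc}$ for all $p<\infty$. As $X+\nabla\omega$ is divergence free and $u\in C^2$, the function $z=u_{m-1}-\omega u$ satisfies
\[
-\Delta_gz=Xu+2\langle\nabla\omega,\nabla u\rangle-\omega u_1-qu .
\]
Take $U=(u_0,\dots,u_{m-2},z,\p_1u,\dots,\p_nu)$. The other components satisfy
\[
\Delta_gu_k=-u_{k+1},\qquad \Delta_g\p_iu=-\p_iu_1+[\Delta_g,\p_i]u,
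\]
where we substitute $u_{m-1}=z+\omega u$. The commutator has order two, so that term is bounded by $C(|U|+|\nabla U|)$. Hence \eqref{eq_system} holds with $V=C(1+|\nabla\omega|)$. The rescaled $W^{2m-1,p}$ estimates for $u$ and the equation for $z$ give \eqref{eq_system_int}.
\end{proof}

The form of \eqref{eq_system} is unchanged if $g$ is replaced by a fixed conformal metric. By the H\"older and Sobolev inequalities,
\begin{equation}\label{eq_sobolev}
\|Vf\|_{L^2}\le C\|\nabla f\|_{L^2},\qquad f\in H^1_0(N_0).
\end{equation}

Let $D\Subset N_0$ be open. We call a real function $\sigma$, smooth near $\overline D$, a \emph{Carleman weight} on $D$ if $d\sigma\ne0$ on $\overline D$ and, for some metric $h$ conformal to $g$,
\[
\nabla_h^2\sigma(e,e)+\nabla_h^2\sigma(e',e')>0\quad\text{on }\overline D
\]
for all $h$-orthonormal $e,e'$ with $e$ parallel to $\nabla_h\sigma$. H\"ormander's estimate \cite[Theorem 8.3.1]{Hormander} states that then
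\begin{equation}\label{eq_hormander}
\tau^3\|e^{\tau\sigma}f\|_{L^2}^2+\tau\|e^{\tau\sigma}\nabla f\|_{L^2}^2\le C\|e^{\tau\sigma}\Delta_hf\|_{L^2}^2,\qquad f\in H^2_0(D),
\end{equation}
for large $\tau$. For open sets $O,S\subset D$ and $0<\theta<1$, we say that $(O,S,D)$ \emph{has exponent $\theta$} if there is $C$ such that
\[
\|u\|_{L^2(O)}\le C\|u\|_{L^2(S)}^\theta\|u\|_{L^2(D)}^{1-\theta}
\]
for all solutions $u\in L^2(D)$ of the equations under consideration.

\begin{prop}\label{prop_holder}
The following holds for both $Lu=0$ and $L^tu=0$.

(i) Let $\sigma$ be a Carleman weight on $D$, let $\chi\in C_0^\infty(D)$, and let $s_-<s_0<s_+$. Assume that $\sigma\le s_+$ on $\supp\chi$, and that
\[
\supp d\chi\subset S\cup\{\sigma<s_-\},\qquad O\subset S\cup\{\chi=1,\ \sigma>s_0\}.
\]
Then $(O,S,D)$ has exponent $(s_0-s_-)/(s_+-s_-)$.

(ii) If $D\subset\Ni$ is connected, $S\neq\emptyset$ and $O\Subset D$, then $(O,S,D)$ has some exponent $\theta>0$. In particular, a solution on a connected open set which vanishes on a nonempty open subset is zero.
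\end{prop}

\begin{proof}
Apply \eqref{eq_hormander} to $\chi\cJ u$. By \eqref{eq_sobolev}, the terms coming from the right hand side of \eqref{eq_system} are absorbed for large $\tau$. The set $\supp d\chi\cap\{\sigma\ge s_-\}$ is a compact subset of $S$. Estimating the commutator by \eqref{eq_system_int}, we get
\[
\|u\|_{L^2(O)}\le Ce^{\tau(s_+-s_0)}\|u\|_{L^2(S)}+Ce^{-\tau(s_0-s_-)}\|u\|_{L^2(D)}.
\]
With a larger $C$ this holds for all $\tau\ge0$, and optimizing in $\tau$ gives (i). The reciprocal of the distance to a point is a Carleman weight on small annuli around that point. So (i) yields a three ball inequality, and (ii) follows by iterating it along finitely many chains of balls.
\end{proof}

Now let $L_1,L_2$ be two operators as above.

\begin{defn}
A product solution on an open set $\Omega\subset\Ni\times\Ni$ is a continuous function $K$ such that $L_1K(\cdot,y)=0$ for each $y$ and $L_2^tK(x,\cdot)=0$ for each $x$, on the corresponding slices of $\Omega$.
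\end{defn}

Proposition \ref{prop_holder} (ii), applied in each variable on products of balls, shows that product solutions have the unique continuation property on connected open sets.

We also need their mixed derivatives. Let $A$ be one of the operations $\nabla^k$ in \eqref{eq_interior}, or $\cJ$, or $\nabla\cJ$, for the equation $L_1u=0$. Let $A'$ be such an operation for $L_2^tu=0$, and denote the operator of Proposition \ref{prop_system} for this equation by $\cJ'$. The value of $Au$ at a point is a bounded functional of the $L^2$ solution $u$, and this functional depends continuously on the point. So it is given by integration against an $L^2$ function, and the same is true of $A'$. By Fubini's theorem, $A_x$ and $A'_y$ commute on product solutions and each preserves the equation in the other variable. Moreover $A_xA'_yK$ is continuous, and
\begin{equation}\label{eq_mixed}
|A_xA'_yK(x,y)|\le Cr^{-C}\|K\|_{L^2(B(x,r)\times B(y,r))}.
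\end{equation}
It follows that $L^2_{\rm loc}$ limits of product solutions are product solutions. In $N_0\times N_0$, the matrix $\K=\cJ_x\cJ'_yK$ has $K$ as an entry. It belongs to $C^1\cap H^2_{\rm loc}$ by \eqref{eq_system_int} in each variable, and
\begin{equation}\label{eq_product_system}
|\Delta_{g,x}\K|+|\Delta_{g,y}\K|\le C|\nabla\K|+V(y)|\K|,\qquad V\in L^n(N_0).
\end{equation}

The next result is proved by the method of doubly orthogonal bases, as in \cite{Zeriahi,OA1,CJLT}.

\begin{prop}\label{prop_cross}
For $i=1,2$, let $D_i\Subset\Ni$ be open and connected, and let $O_i,S_i\Subset D_i$ be nonempty open sets such that $(O_i,S_i,D_i)$ has exponent $\theta_i$, where $\theta_1+\theta_2>1$. Let $K$ be a bounded product solution on $(D_1\times S_2)\cup(S_1\times D_2)$. Then there is a product solution on $O_1\times O_2$ which equals $K$ on $O_1\times(O_2\cap S_2)$. The same holds with the roles of the two variables exchanged.
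\end{prop}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of $L^2$ solutions of $L_1u=0$ in $D_1$. Restriction of solutions to a relatively compact subset factors through the embedding $H^1\subset L^2$ on a smooth bounded domain, so its singular values are $\cO(j^{-1/n})$. For any $k$, the restriction $\mathcal H\to L^2(S_1)$ is a composition of $k$ such maps. It is injective by unique continuation. Hence $\mathcal H$ has an orthonormal basis $(e_j)$, orthogonal in $L^2(S_1)$, such that the numbers $\mu_j=\|e_j\|_{L^2(S_1)}>0$ decay faster than any power of $j$. Set
\[
c_j(y)=\mu_j^{-2}\int_{S_1}K(x,y)\overline{e_j(x)}\,dV_g(x),\qquad y\in D_2 .
\]
Then $L_2^tc_j=0$ and $\|c_j\|_{L^2(D_2)}\le C\mu_j^{-1}$. For $y\in S_2$, the $c_j(y)$ are the coefficients of $K(\cdot,y)\in\mathcal H$ in the basis $(e_j)$, so $\|c_j\|_{L^2(S_2)}\le C$. Therefore
\[
\|e_j\|_{L^2(O_1)}\|c_j\|_{L^2(O_2)}\le C\mu_j^{\theta_1+\theta_2-1},
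\]
and $\sum_je_j(x)c_j(y)$ converges in $L^2(O_1\times O_2)$ to the required product solution. The proof uses only properties shared by the two equations.
\end{proof}

In the rest of the paper we assume the hypotheses of Theorem \ref{thm_main} or \ref{thm_schr}. Proposition \ref{prop_app} provides a manifold $N\supset M$, a ball $E\Subset\Ni\setminus M$, and bounded extensions of the coefficients which agree outside $M$, such that the operators
\[
L_j:\mathcal D=\{u\in H^{2m}(\Ni):\mathcal Bu=0\text{ on }\p N\}\to L^2(N)
\]
have inverses $\cG_j$, with $\cG_1f=\cG_2f$ in $E$ for $f\in C_0^\infty(E)$. Consider the largest open subset of $\Ni$ on which the coefficients of $L_1$ and $L_2$ agree almost everywhere, and let $W$ be its component containing $E$. Our goal is to prove that $W=\Ni$.

\begin{prop}\label{prop_green}
Off the diagonal of $\Ni\times\Ni$, the kernel $G_j$ of $\cG_j$ is a product solution for the pair $L_j,L_j^t$. For $x\ne y$ in a compact subset of $\Ni$,
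\begin{equation}\label{eq_green}
|\Delta_{g,x}^kG_j(x,y)|\le Cd_g(x,y)^{\frac32-n},\qquad 0\le k\le m-1 .
\end{equation}
Moreover, $G_1=G_2$ on $W\times W$ off the diagonal.
\end{prop}

\begin{proof}
Let $B_1=B(x_0,r)$ and $B_2=B(y_0,r)$ be small disjoint balls. If $f\in L^2(B_2)$, then $\cG_jf$ solves $L_ju=0$ in $B_1$. So for $x\in B_1$ we have $\cG_jf(x)=\int G_j(x,y)f(y)\,dV_g(y)$, with $G_j(x,\cdot)\in L^2(B_2)$ depending continuously on $x$. Taking $f=L_j\eta$ with $\eta\in C_0^\infty(B_2)$ shows that $L_j^tG_j(x,\cdot)=0$. Hence $G_j$ is continuous.

By \eqref{eq_interior}, evaluation at $y_0$ of solutions of $L_j^tu=0$ is integration against some $f_0\in L^2(B_2)$ with $\|f_0\|_{L^2}\le Cr^{-n/2}$. Thus $G_j(\cdot,y_0)=\cG_jf_0$ in $B_1$, which gives the equation in $x$. The vector $U=((-\Delta_g)^k\cG_jf_0)_{k=0}^{m-1}$ satisfies $\|U\|_{H^2(\Ni)}\le Cr^{-n/2}$. Since $H^2\subset L^{2n/(n-3)}$, the exponent being $\infty$ when $n=3$, we get $\|U\|_{L^2(B_1)}\le Cr^{(3-n)/2}$. Now \eqref{eq_system_scale}, with $r$ comparable to $d_g(x_0,y_0)$, gives \eqref{eq_green}.

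For $f\in C_0^\infty(E)$, the function $(\cG_1-\cG_2)f$ solves $L_1u=0$ in $W$ and vanishes in $E$, hence in $W$. By transposition, $(\cG_1^t-\cG_2^t)f$ vanishes in $E$ for every $f\in C_0^\infty(W)$. It solves $L_1^tu=0$ in $W$, so it vanishes in $W$. This is the last assertion.
\end{proof}

We can therefore define a product solution for the pair $L_1,L_2^t$ by
\begin{equation}\label{eq_K}
K(x,y)=\begin{cases}G_1(x,y),&y\in W,\\ G_2(x,y),&x\in W,\end{cases}\qquad x\ne y .
\end{equation}

\section{Continuation of the mixed kernel based on negatively curved conformal metrics}
\label{sec_cont}

Suppose that $W\ne\Ni$. Take a point of $W$ close to a point of $\p W\cap\Ni$. The largest geodesic ball around it contained in $W$ touches $\p W$ at some $x_*\in\Ni$. So there is a smooth function $\beta$ near $x_*$ with $\beta(x_*)=0$, $|d\beta|_g=1$ and $\{\beta<0\}\subset W$. For a large constant $a$, set
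\[
g_0=e^{-2a\beta}g,\qquad \psi=-\beta+a\beta^2-d_g(\cdot,x_*)^2 .
\]
The formula $\nabla^2_{e^{2\phi}g}\psi=\nabla_g^2\psi-d\phi\otimes d\psi-d\psi\otimes d\phi+\langle d\phi,d\psi\rangle_g\,g$ gives $\nabla^2_{g_0}\psi=(a-2)g-\nabla_g^2\beta$ at $x_*$. We fix $a$ so that this form is positive definite. Then $\psi(x_*)=0$ and, near $x_*$,
\begin{equation}\label{eq_psi}
\nabla_{g_0}^2\psi>0,\qquad d\psi\ne0,\qquad \psi\le-d_g(\cdot,x_*)^2\ \text{ outside }W .
\end{equation}

In this section and the next, the distance $d$, balls and convexity refer to $g_0$. Let $d_*=d(\cdot,x_*)$ and $B_r=\{d_*<r\}$. Fix $R>0$ so small that the following conditions hold. The set $\overline{B_{2R}}$ lies in a coordinate ball $N_0$, and the balls $B_r$, $r\le 3R$, are normal and geodesically convex. On $\overline{B_{2R}}$ we have \eqref{eq_psi} and $\nabla^2_{g_0}d_*^2\ge g_0$, and the sectional curvature of $g_0$ is at most $2R^{-2}-1$. Finally, $W\not\subset B_R$. Write $B=B_R$ and
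\[
\phi_0=\log\frac{R}{R^2-d_*^2},\qquad\text{so that }\ \nabla_{g_0}^2\phi_0\ge R^{-2}g_0\ \text{ on }B .
\]

\begin{prop}\label{prop_metric}
Let $\varphi$ be smooth, bounded and convex on $B$, and put $\phi=\phi_0+\varphi$ and $h=e^{2\phi}g_0$. Then $(B,h)$ is complete and simply connected, with sectional curvature at most $-e^{-2\phi}$. Its distance $\rho$ is smooth off the diagonal. If the curvature is at most $-\kappa<0$ along the geodesic joining $x\ne y$, then the Hessian of $\rho$ for the metric $h\oplus h$ satisfies
\begin{equation}\label{eq_hessian}
\nabla^2\rho\big((\xi,\eta),(\xi,\eta)\big)\ge\tfrac14\min(\kappa\rho,\rho^{-1})\big(|\xi^\perp|_h^2+|\eta^\perp|_h^2\big)
\end{equation}
at $(x,y)$. Here $\perp$ denotes the component orthogonal to the geodesic.
\end{prop}

\begin{proof}
The metric is complete because $e^\phi\ge c/(R-d_*)$. If $e_1,e_2$ are $g_0$-orthonormal, the curvature of $h$ on their span is
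\[
e^{-2\phi}\Big(\sec_{g_0}(e_1,e_2)-\sum_{i=1}^2\nabla_{g_0}^2\phi(e_i,e_i)+\sum_{i=1}^2(e_i\phi)^2-|d\phi|_{g_0}^2\Big)\le-e^{-2\phi}.
\]
The Cartan--Hadamard theorem gives the smoothness of $\rho$. By the second variation formula, the left hand side of \eqref{eq_hessian} is at least $\int_0^\rho(|J'|^2+\kappa|J|^2)\,ds$, where $J$ is the normal Jacobi field with end values $\xi^\perp,\eta^\perp$. At either end point, $|J|^2\le2\rho^{-1}\int_0^\rho|J|^2ds+2\rho\int_0^\rho|J'|^2ds$. This proves \eqref{eq_hessian}.
\end{proof}

The next argument is the continuation across strict product surfaces of \cite{OA1,CJLT}, in a case where the weights can be written down.

\begin{prop}\label{prop_local}
Let $\rho$ be as in Proposition \ref{prop_metric}, let $\rho(x_0,y_0)=1$, and let $\mathcal N$ be an open neighborhood of $(x_0,y_0)$. Given a product solution on $\mathcal N\cap\{\rho>1\}$, there are connected open sets $O_1\ni x_0$, $O_2\ni y_0$ with $O_1\times O_2\subset\mathcal N$, and a product solution on $O_1\times O_2$ which agrees with the given one where $\rho>1$.
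\end{prop}

\begin{proof}
Take $h$-normal coordinates $x=(x_1,x')$ at $x_0$ and $y=(y_1,y')$ at $y_0$ such that $d\rho=dx_1+dy_1$ at the origin. By \eqref{eq_hessian}, there is $c>0$ with
\[
\rho-1\ge x_1+y_1+4c(|x'|^2+|y'|^2)-C(|x|^3+|y|^3).
\]
Setting $\sigma(x)=x_1-cx_1^2+3c|x'|^2$, we get, near the origin,
\begin{equation}\label{eq_gap}
\rho-1\ge\sigma(x)+\sigma(y)+\tfrac c2(|x|^2+|y|^2).
\end{equation}
Let $\vartheta(s)=s-cs^2$. Then $\vartheta(\sigma)=x_1-2cx_1^2+3c|x'|^2+\cO(|x|^3)$ is a Carleman weight near $0$.

We use $(\sigma,x')$ as coordinates. For small $r$, $\ell=cr^2/5$ and $0<\delta\ll\ell$, let
\begin{align*}
D_1&=\{-\ell<\sigma<2\ell,\ |x'|<3r\},\\
D_1'&=\{-\ell+\delta<\sigma<\ell+2\delta,\ |x'|<2r\},\\
S_1&=D_1'\cap\big(\{\sigma>\ell+\delta\}\cup\{|x'|>r\}\big),\qquad O_1=D_1'\cap\{\sigma>-\delta\}.
\end{align*}
Define $D_2,S_2,O_2$ in the same way in the variable $y$. By \eqref{eq_gap}, the closures of $D_1\times S_2$ and $S_1\times D_2$ lie in $\mathcal N\cap\{\rho>1\}$. Choose $\chi\in C_0^\infty(D_1')$ equal to $1$ near $\{-\ell+2\delta\le\sigma\le\ell+\delta,\ |x'|\le r\}$, and likewise in $y$. By Proposition \ref{prop_holder} (i), each triple $(O_i,S_i,D_i)$ has exponent
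\[
\frac{\vartheta(-\delta)-\vartheta(-\ell+2\delta)}{\vartheta(\ell+2\delta)-\vartheta(-\ell+2\delta)} .
\]
This tends to $(1+c\ell)/2>1/2$ as $\delta\to0$. For small $\delta$, Proposition \ref{prop_cross} gives a product solution on $O_1\times O_2$ which agrees with the given one on $O_1\times(O_2\cap S_2)$. Any point of $(O_1\times O_2)\cap\{\rho>1\}$ is joined to this set by increasing the coordinate $\sigma(y)$, and $\rho$ increases along this path when $r$ is small. Unique continuation finishes the proof.
\end{proof}

The main result of this section is the following.

\begin{prop}\label{prop_cont}
There is $t_0>0$ such that the set $Y=\{y\in B:\psi(y)>-t_0\}$ satisfies $Y\setminus W\subset B_{R/20}$, and there is a product solution $K$ on $\{(x,y)\in B\times Y:x\ne y\}$ with $K=G_1$ for $y\in Y\cap W$.
\end{prop}

\begin{proof}
\textit{Step 1. Continuation at a fixed distance from the diagonal.}
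Let
\begin{gather*}
D_1=B_{2R}\setminus\overline{B_{R/8}},\qquad O_1=B\setminus\overline{B_{R/4}},\qquad S_1=O_1\cap W,\\
D_2=B_{R/10},\qquad S_2=B_{R/20}\cap W .
\end{gather*}
The set $S_1$ is nonempty, since $W$ is connected, $x_*\in\overline W$ and $W\not\subset B$. By Proposition \ref{prop_holder} (ii), $(O_1,S_1,D_1)$ has an exponent $\theta_1>0$ for both $L_1$ and $L_2^t$.

Take $\chi_0\in C_0^\infty(B_{R/20})$ equal to $1$ near $x_*$. By \eqref{eq_psi}, $\psi$ is a Carleman weight, $\{\psi>0\}\subset W$, and $\supp d\chi_0\subset S_2\cup\{\psi<-s\}$ for some $s>0$. Let $\chi$ be the product of $\chi_0$ and a function of $\psi$ which equals $1$ for $\psi\le\delta$ and $0$ for $\psi\ge2\delta$. Let $O_2$ be a ball around $x_*$ on which $\chi=1$ and $\psi>-\delta$. By Proposition \ref{prop_holder} (i), $(O_2,S_2,D_2)$ has exponent $(s-\delta)/(s+2\delta)$. We fix $\delta$ so that this exceeds $1-\theta_1$.

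Proposition \ref{prop_cross}, applied to \eqref{eq_K}, gives a product solution on $O_1\times O_2$ which equals $G_1$ for $y\in W$. For $x\in W$ it equals $G_2$, by unique continuation in $y$ from $O_2\cap W$. In the same way we extend \eqref{eq_K} to $O_2\times O_1$, which is disjoint from $O_1\times O_2$.

By \eqref{eq_psi}, we can choose $t_0$ so that $Y\setminus W\subset O_2$. Put
\[
\Omega=\{(x,y)\in(B\times Y)\cup(Y\times B):x\ne y\},\qquad T=\overline{B_{R/4}}\setminus W .
\]
A point of $\Omega\setminus(T\times T)$ has a component in $W$, or lies in $O_1\times O_2$ or in $O_2\times O_1$. So we have a product solution $K$ on $\Omega\setminus(T\times T)$ which agrees with \eqref{eq_K}.

\textit{Step 2. An exhaustion of $\Omega$.}
Let $\varphi\ge0$ be a smooth convex nondecreasing function of $\psi$ which vanishes exactly where $\psi\le-t_0$. For $\lambda\ge0$, let $\rho_\lambda$ be the distance of $e^{2(\phi_0+\lambda\varphi)}g_0$, and set
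\[
\Omega_\lambda=\Omega\setminus\{(x,y)\in T\times T:\rho_\lambda(x,y)\le1\}.
\]
For $\lambda\le\lambda'$ we have $\rho_\lambda\le\rho_{\lambda'}\le e^{C(\lambda'-\lambda)}\rho_\lambda$. Since $\varphi>0$ on $Y$, we also have $\rho_\lambda\to\infty$ pointwise on $\Omega$ as $\lambda\to\infty$. So the open sets $\Omega_\lambda$ increase to $\Omega$, and $\Omega_\lambda=\bigcup_{\lambda'<\lambda}\Omega_{\lambda'}$ for $\lambda>0$.

A $g_0$-geodesic segment in $\overline{B_{R/4}}$ has length at most $8/15$ for the metric $e^{2\phi_0}g_0$. Hence $\Omega_0=\Omega\setminus(T\times T)$. If $x,y\in T\setminus Y$, then $\varphi$ vanishes on the segment joining them, by convexity, and so $\rho_\lambda(x,y)<1$ for all $\lambda$. Consequently
\[
\Sigma_\lambda=\{(x,y)\in T\times T:\rho_\lambda(x,y)=1\}
\]
is a compact subset of $\Omega$.

There is at most one extension of $K$ from $\Omega_0$ to a product solution on $\Omega_\lambda$. Indeed, let $(x,y)\in\Omega_\lambda\setminus\Omega_0$ with, say, $y\in Y$. Move $x$ away from $y$ along the $\rho_\lambda$-geodesic through these points until it leaves $T$. This path joins $(x,y)$ to $\Omega_0$ within $\Omega_\lambda$, and unique continuation applies. It therefore suffices to show that an extension to $\Omega_\lambda$ extends further to $\Omega_{\lambda'}$ for some $\lambda'>\lambda$.

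\textit{Step 3. Crossing $\Sigma_\lambda$.}
Let $K$ be defined on $\Omega_\lambda$, and let $z=(x_0,y_0)\in\Sigma_\lambda$. Proposition \ref{prop_local} gives a product solution $K_z$ on a connected neighborhood $O'\times O''\subset\Omega$ of $z$, equal to $K$ where $\rho_\lambda>1$. Choose $\tilde x\in O'$ with $\rho_\lambda(\tilde x,y_0)>1$. If $y\notin T$ is close to $y_0$, then $K(\cdot,y)$ and $K_z(\cdot,y)$ are both defined on $O'$ and agree near $\tilde x$, so they agree on $O'$. The same reasoning applies to $x\notin T$ close to $x_0$. Thus there is a ball $\mathsf B(z,3r_z)$ in the product manifold such that $K_z=K$ on $\mathsf B(z,3r_z)\cap\Omega_\lambda$.

Suppose that $\mathsf B(z,r_z)$ meets $\mathsf B(z',r_{z'})$, with $r_{z'}\le r_z$. The second ball lies in $\mathsf B(z,3r_z)$ and meets $\Omega_\lambda$, so $K_z=K_{z'}$ on it. Hence $K$ extends to the union of $\Omega_\lambda$ and the balls $\mathsf B(z,r_z)$, $z\in\Sigma_\lambda$. By the compactness of $T\times T$, this union contains $\Omega_{\lambda'}$ when $\lambda'-\lambda$ is small. So $K$ extends to all of $\Omega$.
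\end{proof}

\section{Carleman estimates and polynomial bounds near the diagonal}
\label{sec_bound}

The construction above gives no information on the size of $K$ as $x\to y$. In this section we prove that it grows at most polynomially. For large $\lambda$ we use the metric
\[
h=e^{2\phi}g_0,\qquad \phi=\phi_0+\lambda\psi,
\]
to which Proposition \ref{prop_metric} applies. We write $\rho$ for its distance, $\kappa=e^{-2\phi(y)}$, and $d\mu=dV_h(x)\,dV_h(y)$. Until the end of the proof of Proposition \ref{prop_carleman}, gradients, Hessians, Laplacians and norms refer to $h$. We work in the set
\[
\mathcal R_\lambda=\{(x,y)\in B_{R/2}\times B_{R/2}:0<d(x,y)<\lambda^{-4}\}.
\]
All constants, including those implicit in $\simeq$, are independent of $\lambda$.

\begin{prop}\label{prop_distance}
For large $\lambda$ we have, on $\mathcal R_\lambda$,
\begin{gather}
e^{-2\phi(x)}\simeq\kappa,\qquad \kappa\rho^2\simeq d^2,\qquad |\nabla_x^2\rho|+|\nabla_y^2\rho|\le C/\rho,\label{eq_d1}\\
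\nabla^2\rho\big((\xi,\eta),(\xi,\eta)\big)\ge c\kappa\rho\,(|\xi^\perp|^2+|\eta^\perp|^2),\label{eq_d2}\\
|(\Delta_x-\Delta_y)\rho|\le C\lambda^{-1}\kappa\rho .\label{eq_d3}
\end{gather}
\end{prop}

\begin{proof}
On the ball $B(y,2d(x,y))$ we have $\phi=\phi(y)+\cO(\lambda^{-3})$. Hence the $h$-geodesic from $y$ to $x$ stays in this ball, and the first two relations in \eqref{eq_d1} hold. Then \eqref{eq_d2} follows from \eqref{eq_hessian}.

Fix $y_0\in B_{R/2}$ and consider the constant multiple $\hat h=\lambda^2e^{-2\phi(y_0)}h$ in the coordinates $\lambda(x-y_0)$. On the unit ball these metrics are uniformly elliptic and bounded in $C^\infty$, uniformly in $\lambda$ and $y_0$. So their squared distances $\hat\rho^2$ are bounded in $C^\infty$ on a fixed neighborhood of the origin, and $\hat\rho\simeq\lambda d$ there. This gives the last bound in \eqref{eq_d1}, which is invariant under constant scalings of the metric.

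Since $|\nabla_x\rho|=|\nabla_y\rho|=1$, we have
\[
2\rho\,(\Delta_x-\Delta_y)\rho=(\Delta_x-\Delta_y)\rho^2=(\Delta_{\hat h,x}-\Delta_{\hat h,y})\hat\rho^2 .
\]
Both Laplacians of $\hat\rho^2$ equal $2n+\cO(\hat\rho^2)$, so the right hand side is $\cO(\hat\rho^2)$. It is also smooth and odd under the exchange of $x$ and $y$. Taylor expansion in $x-y$ at fixed $x+y$ shows that it is $\cO(\hat\rho^3)$. On $\mathcal R_\lambda$ we have $\hat\rho^3\le C\lambda^3d^3\le C\lambda^{-1}\kappa\rho^2$, which proves \eqref{eq_d3}.
\end{proof}

The weight in the next estimate vanishes near the diagonal, so the estimate applies to functions of unknown growth. It will be important that $\tau$ can be fixed independently of $\lambda$.

\begin{prop}\label{prop_carleman}
There are $C,\tau_0,\lambda_0$ with the following property. Let $\tau\ge\tau_0$, $\lambda\ge\lambda_0$, $\varepsilon>0$ and $\varrho=\max(\rho-\varepsilon,0)$. Then every $f\in H^2$ with compact support in $\mathcal R_\lambda$ satisfies
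\begin{equation}\label{eq_carleman}
\tau\int\kappa\rho\big(\varrho^\tau|\nabla f|^2+\tau^2\varrho^{\tau-2}|f|^2\big)d\mu\le C\int\rho\varrho^\tau\big(|\Delta_xf|^2+|\Delta_yf|^2\big)d\mu .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $f$ is real and smooth, and that $\tau\ge4$. Put $w=\varrho^\tau$ and
\[
I=\int\kappa\rho w|\nabla f|^2d\mu,\qquad I^\perp=\int\kappa\rho w\big(|\nabla_x^\perp f|^2+|\nabla_y^\perp f|^2\big)d\mu .
\]
Let $I_\Delta$ be the integral on the right hand side of \eqref{eq_carleman}. We use the classical multiplier identity
\begin{equation}\label{eq_multiplier}
\int\Big(\square f\,\langle\nabla\Phi,\nabla f\rangle+\nabla^2\Phi(\nabla f,\nabla f)-\tfrac12\square\Phi\,\langle\nabla f,\nabla f\rangle\Big)=0 .
\end{equation}
It holds for any pseudo-Riemannian metric with Laplacian $\square$ and any $\Phi\in C^2$, because the integrand is the divergence of $\langle\nabla\Phi,\nabla f\rangle\nabla f-\frac12\langle\nabla f,\nabla f\rangle\nabla\Phi$.

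\textit{Step 1. The derivatives orthogonal to the geodesic.}
Apply \eqref{eq_multiplier} to the metric $h\oplus(-h)$, which has the same connection and volume as $h\oplus h$, and to $\Phi=\Phi(\rho)$ with $\Phi'=w$. Here $\square=\Delta_x-\Delta_y$, the gradient of $f$ is $\zeta=(\nabla_xf,-\nabla_yf)$, and the gradient $Z=(\nabla_x\rho,-\nabla_y\rho)$ of $\rho$ is a null vector. Thus $\square\Phi=w\,\square\rho$, and
\begin{multline*}
\int\big(w'(Zf)^2+w\nabla^2\rho(\zeta,\zeta)\big)d\mu\\
=-\int w\,\square f\,Zf\,d\mu+\frac12\int w\,\square\rho\,\big(|\nabla_xf|^2-|\nabla_yf|^2\big)d\mu .
\end{multline*}
Since $w'=\tau\varrho^{\tau-1}$ and $\varrho\le\rho$, we have $|w\,\square f\,Zf|\le w'(Zf)^2+\tau^{-1}\rho w|\square f|^2$. Using \eqref{eq_d2} and \eqref{eq_d3}, we obtain
\begin{equation}\label{eq_perp}
I^\perp\le C\tau^{-1}I_\Delta+C\lambda^{-1}I .
\end{equation}

\textit{Step 2. The full gradient.}
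Fix $y$ and let $\p_\rho=\nabla_x\rho$. Apply \eqref{eq_multiplier} on $(B,h)$ in the variable $x$, with $\Phi'=w_1=\tau^{-1}\rho\varrho^{\tau+1}$. By the Hessian bound in \eqref{eq_d1},
\[
\frac12\int w_1'\big(|\p_\rho f|^2-|\nabla_x^\perp f|^2\big)dV_h\le\int w_1\big(|\Delta_xf|\,|\nabla_xf|+C\rho^{-1}|\nabla_xf|^2\big)dV_h .
\]
We have $\rho w\le w_1'\le2\rho w$ and $w_1\le\tau^{-1}\rho^2w$. For large $\tau$ it follows that
\[
\int\rho w|\nabla_xf|^2dV_h\le C\int\rho w|\nabla_x^\perp f|^2dV_h+\frac C\tau\int\rho^3w|\Delta_xf|^2dV_h .
\]
Multiply by $\kappa$, integrate in $y$, and use $\kappa\rho^2\le C$. The same argument applies with $x$ and $y$ exchanged, since $e^{-2\phi(x)}\simeq\kappa$. So $I\le CI^\perp+C\tau^{-1}I_\Delta$. Together with \eqref{eq_perp}, this gives $\tau I\le CI_\Delta$ for large $\lambda$.

\textit{Step 3. The term of order zero.}
Fix $y$ and integrate the divergence of $\rho\varrho^{\tau-1}f^2\p_\rho$ in $x$. As $\Delta_x\rho\ge0$, we get
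\[
(\tau-1)\int\rho\varrho^{\tau-2}f^2dV_h\le2\int\rho\varrho^{\tau-1}|f|\,|\p_\rho f|\,dV_h .
\]
By the Cauchy--Schwarz inequality, $(\tau-1)^2\int\kappa\rho\varrho^{\tau-2}f^2d\mu\le4I$. This completes the proof.
\end{proof}

\begin{prop}\label{prop_poly}
There are a ball $Y_0\Subset Y$ centered at $x_*$ and a constant $C$ such that $|K(x,y)|\le Cd(x,y)^{-C}$ for $y\in Y_0$ and $x\in B_{R/2}\setminus\{y\}$.
\end{prop}

\begin{proof}
For $0<t\le t_0/2$ and small $r>0$, define
\[
\cM(t,r)=1+\sup\{|K(x,y)|:\ x,y\in\overline{B_{R/2}},\ \psi(y)\ge-t,\ d(x,y)\ge r\}.
\]
This is finite by Proposition \ref{prop_cont}. We shall find $c_0,C_0,C>0$ such that
\begin{equation}\label{eq_recursion}
\cM(t-s,C_0\lambda^{-4}e^{-\lambda s})\le e^{C\lambda}\cM(t,c_0\lambda^{-4})
\end{equation}
for all large $\lambda$ and all $3/\lambda\le s<t\le t_0/2$. In this proof $\nabla_0$ denotes the gradient of $g_0\oplus g_0$, measured in that metric.

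\textit{Step 1. Applying the Carleman estimate.}
Let $\varepsilon=\lambda^{-4}e^{-\lambda t}$. By \eqref{eq_d1},
\begin{equation}\label{eq_ratio}
\rho/\varepsilon\simeq e^{\lambda(\psi(y)+t)}\lambda^4d\quad\text{on }\mathcal R_\lambda .
\end{equation}
Put
\[
\chi(x,y)=\chi_1(\lambda^4d(x,y))\,\chi_2(\lambda(\psi(y)+t))\,\chi_3(y).
\]
Here $\chi_1\in C_0^\infty((-1,1))$ equals $1$ on $[-1/2,1/2]$, $\chi_2\in C^\infty(\R)$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and $\chi_3\in C_0^\infty(B_{R/3})$ equals $1$ on $B_{R/4}$. With $\K$ as in \eqref{eq_product_system}, set
\[
f=\Theta\chi\K,\qquad \Theta=e^{-\frac{n-2}2(\phi(x)+\phi(y))}.
\]
The factor $\Theta$ removes the first order term produced by the conformal change, since
\[
\Delta_h\big(e^{-\frac{n-2}2\phi}u\big)=e^{-\frac{n+2}2\phi}\big(\Delta_{g_0}u+\cO(\lambda^2)u\big).
\]
Hence \eqref{eq_product_system} gives
\[
|\Delta_{h,x}f|+|\Delta_{h,y}f|\le C\kappa\big(|\nabla_0f|+(\lambda^2+V(y))|f|+\Theta\mathcal E\big),
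\]
where $\mathcal E=\lambda^8(|\K|+|\nabla_0\K|)$ on $\supp d\chi$ and $\mathcal E=0$ elsewhere. We may cut $f$ off near the diagonal, within the set $\{\rho<\varepsilon\}$ where the weights vanish, and apply \eqref{eq_carleman} to its entries. In terms of the measure $d\tilde\mu=\kappa^2\rho\varrho^\tau d\mu$ on $\{\rho>\varepsilon\}$ and the quantity
\[
\mathcal I=\int\big(|\nabla_0f|^2+\tau^2\kappa^{-1}\varrho^{-2}|f|^2\big)d\tilde\mu<\infty,
\]
the result is
\begin{equation}\label{eq_absorb}
\tau\mathcal I\le C\int\big(|\nabla_0f|^2+(\lambda^4+V(y)^2)|f|^2+\Theta^2\mathcal E^2\big)d\tilde\mu .
\end{equation}

We have $\kappa^{-1}\varrho^{-2}\ge cd^{-2}\ge c\lambda^8$. Write $d\tilde\mu=\Xi^2dV_{g_0}dV_{g_0}$, where $\Xi\ge0$ is extended by zero to $\{\rho\le\varepsilon\}$. Then $|\nabla_0\Xi|\le C\tau\kappa^{-1/2}\varrho^{-1}\Xi$. Applying \eqref{eq_sobolev} to $\Xi f$ in the variable $y$, we get $\int V(y)^2|f|^2d\tilde\mu\le C\mathcal I$. So all the terms containing $f$ on the right hand side of \eqref{eq_absorb} are bounded by $C\mathcal I$, with $C$ independent of $\tau$, $\lambda$ and $t$. We now fix $\tau$ so large that they are absorbed.

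On $\mathcal R_\lambda$ we have $\Theta\Xi\le e^{C\lambda}$, and $\Theta\Xi\ge e^{-C\lambda}$ where $\rho\ge2\varepsilon$. Therefore
\begin{equation}\label{eq_L2}
\|K\|_{L^2(\{\chi=1,\ \rho\ge2\varepsilon\})}\le e^{C\lambda}\sup_{\rho\ge\varepsilon}\mathcal E .
\end{equation}

\textit{Step 2. Proof of \eqref{eq_recursion}.}
Let $(x,y)\in\supp d\chi$ with $\rho\ge\varepsilon$. Then $\psi(y)\ge-t+1/\lambda$, and $d\ge e^{-C\lambda}$ by \eqref{eq_ratio}. If $y\in\supp d\chi_3$, then $y$ lies in a fixed compact subset of $Y\cap W$, where $K=G_1$. In that case \eqref{eq_mixed} and \eqref{eq_green} give $\mathcal E\le e^{C\lambda}$. Otherwise $\lambda^4d\ge1/2$ or $\lambda(\psi(y)+t)\le2$. By \eqref{eq_ratio}, in both cases $d\ge2c_0\lambda^{-4}$ for a constant $0<c_0\le1/4$. We apply \eqref{eq_mixed} with radius $c_0\lambda^{-4}/2$. Altogether,
\begin{equation}\label{eq_E}
\sup_{\rho\ge\varepsilon}\mathcal E\le e^{C\lambda}\cM(t,c_0\lambda^{-4}).
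\end{equation}

Now let $x,y\in\overline{B_{R/2}}$ satisfy $\psi(y)\ge-t+s$ and $d=d(x,y)\ge C_0\lambda^{-4}e^{-\lambda s}$. In particular $d\ge e^{-C\lambda}$. If $y\in W$, then $|K(x,y)|\le e^{C\lambda}$ by \eqref{eq_green}. If $d\ge c_0\lambda^{-4}$, then $|K(x,y)|\le\cM(t,c_0\lambda^{-4})$. In the remaining case $y\in B_{R/20}$, and $\chi=1$ on $B(x,d/4)\times B(y,d/4)$ because $\lambda s\ge3$. By \eqref{eq_ratio}, we have $\rho\ge2\varepsilon$ on this product if $C_0$ is a large enough constant. Then \eqref{eq_mixed}, \eqref{eq_L2} and \eqref{eq_E} give the required bound on $|K(x,y)|$. This proves \eqref{eq_recursion}.

\textit{Step 3. Iteration.}
Choose $s_*\ge3$ with $C_0e^{-s_*}\le c_0/16$. For $k\ge1$ let $\lambda_k=2^{k-1}\lambda_1$ and $s_k=s_*/\lambda_k$, where $\lambda_1$ is so large that \eqref{eq_recursion} applies and $\sum_ks_k\le t_0/4$. Let $t_1=t_0/2$ and $t_{k+1}=t_k-s_k$. By \eqref{eq_recursion},
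\[
\cM(t_{k+1},c_0\lambda_{k+1}^{-4})\le e^{C\lambda_k}\cM(t_k,c_0\lambda_k^{-4}).
\]
Since $t_k\ge t_0/4$ and $\lambda_1+\dots+\lambda_{k-1}\le\lambda_k$, it follows that $\cM(t_0/4,c_0\lambda_k^{-4})\le Ce^{C\lambda_k}$. We use \eqref{eq_recursion} once more, with $\lambda=\lambda_k$, $t=t_0/4$ and $s=t_0/8$. For large $k$ this gives
\[
\cM(t_0/8,e^{-\lambda_kt_0/8})\le Ce^{C\lambda_k}.
\]
Given a small $r>0$, take the least $k$ with $e^{-\lambda_kt_0/8}\le r$. Then $\lambda_k\le16t_0^{-1}\log(1/r)$, and so $\cM(t_0/8,r)\le Cr^{-C}$. Any sufficiently small ball $Y_0$ around $x_*$ has the required property.
\end{proof}

\section{Proof of Theorems \ref{thm_main} and \ref{thm_schr}}
\label{sec_proof}

We return to the metric $g$, and write $d=d_g$ and $\Delta=\Delta_g$. For a function $F(x,y)$ defined for $y\in Y_0$ and small $d(x,y)>0$, let
\[
\ord F=\inf\{a\ge0:\ F=\cO(d^{-a})\text{ as }d\to0,\text{ locally uniformly in }y\in Y_0\}.
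\]

We identify a trace-free symmetric tensor field of rank $k$ with a family $P(y,\xi)$ of harmonic polynomials in $\xi\in T_yN$, homogeneous of degree $k$. It is called \emph{conformal Killing} if $\sum_j\xi_j(\nabla_jP)(y,\xi)$, written in an orthonormal frame, is divisible by $|\xi|^2$. We use the following theorem of Dairbekov and Sharafutdinov \cite{DS}: on a connected Riemannian manifold, a smooth trace-free conformal Killing tensor field which vanishes on a hypersurface vanishes identically.

The next result gains one order over the elliptic estimate in each variable would suggest for an isolated singularity, which leaves the singular harmonic terms undetermined.

\begin{prop}\label{prop_order}
Let $F$ be continuous with $\ord F<\infty$, and let $F(x,y)=0$ for all $y$ in some nonempty open subset of $Y_0$. Assume that, off the diagonal,
\[
\Delta_xF=f\ \text{ for each }y,\qquad \Delta_yF=f_0+\div_yf_1\ \text{ for each }x,
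\]
in the sense of distributions, where $f,f_0,f_1$ are locally bounded and Borel measurable. Then
\[
\ord F\le\max\{0,\ \ord f-1,\ \ord f_0-1,\ \ord f_1\}.
\]
\end{prop}

\begin{proof}
Suppose that $b=\ord F$ exceeds the right hand side. Choose $0<\delta<\min(b,1/4)$ so that $[b-\delta,b+2\delta]$ contains no integer other than possibly $b$, and
\begin{equation}\label{eq_orders}
F=\cO(d^{-b-\delta}),\qquad f,f_0=\cO(d^{\delta-b-1}),\qquad f_1=\cO(d^{\delta-b}).
\end{equation}
All the bounds below are locally uniform in $y$.

\textit{Step 1. Extracting the leading singularity.}
Identify $T_yN$ with $\R^n$ by an orthonormal frame, and regard functions of $(x,y)$ as functions of $(y,v)$, where $x=\exp_yv$. Write $[u]_t^2=t^{-n}\int_{t/2<|v|<2t}|u|^2dv$. Interior estimates give $[\p_v^\alpha F]_t=\cO(t^{-b-\delta-|\alpha|})$ for $|\alpha|\le2$. Since
\begin{equation}\label{eq_normal}
\Delta_x=\Delta_v+\cO(|v|^2)\p_v^2+\cO(|v|)\p_v ,
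\end{equation}
it follows that $[\Delta_vF]_t=\cO(t^{-b-1})$.

Let $u$ be the product of $F(y,\cdot)$ and a cutoff equal to $1$ near $v=0$, and let $\tilde u=|v|^2\Delta_vu$. Put $v=e^{-s}\theta$ with $|\theta|=1$. Denote by $u_k(z)$ and $\tilde u_k(z)$ the Laplace transforms in $s$ of the projections of $u$ and $\tilde u$ to the spherical harmonics of degree $k$. Then
\[
u_k(z)=\frac{\tilde u_k(z)}{(z+k)(z-k-n+2)},\qquad \operatorname{Re}z>b+\delta,
\]
and $\tilde u_k$ is holomorphic for $\operatorname{Re}z>b-1$. In the inversion formula, move the line of integration from $\operatorname{Re}z=b+2\delta$ to $\operatorname{Re}z=b-\delta$. On both lines the denominators are bounded away from zero, uniformly in $k$. The only pole that can be crossed is the simple pole $z=b$, for $k=b-n+2$. By Plancherel's theorem,
\begin{equation}\label{eq_leading}
[F(y,\cdot)-H(y,\cdot)]_t=\cO(t^{\delta-b}),
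\end{equation}
where $H(y,\cdot)$ is harmonic on $\R^n\setminus\{0\}$ and homogeneous of degree $-b$. In particular, $t^bF(y,tv)\to H(y,v)$ in $L^2_{\rm loc}(Y_0\times(\R^n\setminus\{0\}))$ as $t\to0$. We have $H=0$ unless $k=b-n+2$ is a nonnegative integer.

\textit{Step 2. Showing that $H=0$.}
Assume that $k$ is a nonnegative integer. If $P$ is a harmonic polynomial, homogeneous of degree $k$, then $P(\p_v)|v|^{2-n}=c_kP(v)|v|^{2-n-2k}$ for $v\ne0$, with $c_k\ne0$, see \cite[Chapter 5]{ABR}. Consequently
\[
H(y,v)=P(y,\p_v)|v|^{2-n}
\]
for a trace-free symmetric tensor field $P\in L^2_{\rm loc}(Y_0)$ of rank $k$. It also follows that a homogeneous polynomial $S$ with $S(\p_v)|v|^{2-n}=0$ for $v\ne0$ has zero harmonic part, and so is divisible by $|\xi|^2$.

The operator $Q=\Delta_y-\Delta_x$ has smooth coefficients in the variables $(y,v)$, up to $v=0$. To compute it over a point $y_0$, take normal coordinates at $y_0$ and a frame whose covariant derivative vanishes at $y_0$. Then $v=x-y+\cO(|x|^3+|y|^3)$. By the chain rule and \eqref{eq_normal}, at $y=y_0$ we have
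\[
Q=-2\sum_j\p_{y_j}\p_{v_j}+\sum_j\p_{y_j}^2+\cO(|v|^2)\p_v^2+\cO(|v|^2)\p_y\p_v+\cO(|v|)\p_v .
\]
Dilations of $v$ do not depend on the frame. So after the substitution $v\mapsto tv$, the coefficients of $tQ$ are smooth up to $t=0$. The limit operator $Q_1$ is given over $y_0$ by $-2\sum_j\p_{y_j}\p_{v_j}$ in these coordinates.

Make this substitution in the equation $QF=f_0-f+\div_yf_1$, and multiply by $t^{b+1}$. The operator $t\div_y$ becomes a first order operator whose coefficients are bounded in $C^\infty_{\rm loc}$. By \eqref{eq_orders}, the right hand side is then $\cO(t^\delta)$ in the sense of distributions on $\{v\ne0\}$. Letting $t\to0$, we obtain
\[
0=Q_1H=-2\sum_j\p_{v_j}(\nabla_jP)(y,\p_v)|v|^{2-n}.
\]
Thus $P$ is conformal Killing in the sense of distributions. This equation has injective principal symbol. Indeed, if $\eta\ne0$ and $(\eta\cdot\xi)P(\xi)$ is divisible by the irreducible polynomial $|\xi|^2$, then so is the harmonic polynomial $P$, and $P=0$. Hence $P$ is smooth. It vanishes on an open subset of $Y_0$, so $P=0$ by \cite{DS}.

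Now \eqref{eq_leading} reads $[F(y,\cdot)]_t=\cO(t^{\delta-b})$. The interior estimate for $\Delta_xF=f$ gives $F=\cO(d^{\delta-b})$, which contradicts the definition of $b$.
\end{proof}

We now prove the theorems. As in Sections \ref{sec_cont} and \ref{sec_bound}, suppose that $W\ne\Ni$. Let $X=X^{(1)}-X^{(2)}$ and $q=q^{(1)}-q^{(2)}$. For $x\in B$, $y\in Y_0$, $x\ne y$, set
\[
F=K-G_1,\qquad F_{ij}=(-\Delta_x)^i(-\Delta_y)^jF,\quad 0\le i,j\le m-1 .
\]
The functions $F_{ij}$ are continuous and vanish for $y\in Y_0\cap W$. Their orders $a_{ij}=\ord F_{ij}$ are finite, by Proposition \ref{prop_poly}, \eqref{eq_green}, and \eqref{eq_mixed} applied to $K$ and to $G_1$.

\textit{Step 1. Proving that $a_{i0}\le n-5/2$ for all $i$.}
Let $a_*=n-3/2$ and $G_{1,i}=(-\Delta_x)^iG_1$, so that $\ord G_{1,i}\le a_*$ by \eqref{eq_green}. Off the diagonal we have $L_{1,x}F=0$ and $L^t_{2,y}F=(L_1^t-L_2^t)_yG_1$. Hence
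\begin{align*}
-\Delta_xF_{ij}&=F_{i+1,j}\qquad(i<m-1),\\
-\Delta_xF_{m-1,j}&=-(X^{(1)}+q^{(1)})_xF_{0j},\\
-\Delta_yF_{ij}&=F_{i,j+1}\qquad(j<m-1),\\
-\Delta_yF_{i,m-1}&=\div_y\big(F_{i0}X^{(2)}(y)-G_{1,i}X(y)\big)-q^{(2)}(y)F_{i0}+q(y)G_{1,i}.
\end{align*}
If $m=1$, the vector fields vanish, and Proposition \ref{prop_order} gives $a_{00}\le\max\{0,a_{00}-1,a_*-1\}$. So $a_{00}\le a_*-1$, as claimed.

Let $m\ge2$. Since $L_{1,x}F_{0j}=0$, \eqref{eq_interior} gives $\ord\nabla_xF_{0j}\le a_{0j}+1$. By Proposition \ref{prop_order},
\begin{equation}\label{eq_aij}
a_{ij}\le\max\{0,a'_{ij},a''_{ij}\},
\end{equation}
where
\[
a'_{ij}=\begin{cases}a_{i+1,j}-1,&i<m-1,\\ a_{0j},&i=m-1,\end{cases}\qquad
a''_{ij}=\begin{cases}a_{i,j+1}-1,&j<m-1,\\ \max(a_{i0},a_*),&j=m-1.\end{cases}
\]
Suppose that $\max a_{ij}>a_*$. Among the pairs $(i,j)$ attaining the maximum, take one with $i+j$ least. Since $m-1\ge1$, both $a'_{ij}$ and $a''_{ij}$ are strictly smaller than $a_{ij}$, contrary to \eqref{eq_aij}. Thus $a_{ij}\le a_*$ for all $i,j$. Now \eqref{eq_aij} gives $a_{i0}\le a_*-1$ for $i<m-1$, and then $a_{m-1,0}\le\max\{a_{00},a_*-1\}=a_*-1$.

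\textit{Step 2. Removing the singularity of $F$.}
Fix $y\in Y_0$ and let $U=(F_{i0}(\cdot,y))_{i=0}^{m-1}$. It solves the system \eqref{eq_triangular} for $L_1$ in $B\setminus\{y\}$. By Step 1 and \eqref{eq_system_scale},
\[
U=\cO(d^{\frac94-n}),\qquad \nabla U=\cO(d^{\frac54-n}).
\]
Cutting off a test function at distance $r$ from $y$ produces errors of size $\cO(r^{1/4})$ in the weak form of the system. So $U\in W^{1,p}_{\rm loc}(B)$ for some $p>1$, and the system holds in all of $B$. Iterating the interior $L^p$ estimates, we see that $F(\cdot,y)$ extends to a solution of $L_1u=0$ in $B$. Its local $H^{2m}$ norms are bounded locally uniformly in $y$.

\textit{Step 3. Proving that $X=0$ and $q=0$ in $Y_0$.}
Let $\mathcal A=\cG_1(X+q)$. This is a bounded operator from $H^1(\Ni)$ to $H^2(\Ni)$. For $\eta\in C_0^\infty(Y_0)$, the function
\[
u(x)=\int F(x,y)(L_2\eta)(y)\,dV_g(y)
\]
solves $L_1u=0$ in $B$, by Step 2. If $x\in B\setminus\supp\eta$, the contribution of $K$ to this integral vanishes, because $L_2^tK(x,\cdot)=0$ near $\supp\eta$. For such $x$, therefore,
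\[
u(x)=-\cG_1L_2\eta(x)=-\eta(x)+\mathcal A\eta(x)=\mathcal A\eta(x).
\]
So the function $w=\mathcal A\eta-u$ on $B$ is supported in $\supp\eta$. Extended by zero, it belongs to $\mathcal D$ and satisfies $L_1w=(X+q)\eta$. Hence $w=\mathcal A\eta$ on $N$, and we have shown that
\[
\supp\mathcal A\eta\subset\supp\eta,\qquad \eta\in C_0^\infty(Y_0).
\]

This forces $\mathcal A\eta=0$. To see it, use a partition of unity at a small scale $r$ to write $\eta=\sum_l\eta_l$. There are $\cO(r^{-n})$ terms, supported in balls of radius $r$ with bounded overlap, and $\|\eta_l\|_{H^1}^2\le Cr^{n-2}$. Each $\mathcal A\eta_l$ is supported in the corresponding ball. Using the Poincar\'e inequality twice, we get
\[
\|\mathcal A\eta\|_{L^2}^2\le C\sum_l\|\mathcal A\eta_l\|_{L^2}^2\le Cr^4\sum_l\|\mathcal A\eta_l\|_{H^2}^2\le Cr^4\sum_l\|\eta_l\|_{H^1}^2\le Cr^2 .
\]
Letting $r\to0$ gives $\mathcal A\eta=0$. Thus $X\eta+q\eta=0$ for all $\eta\in C_0^\infty(Y_0)$. Taking $\eta$ locally equal to $1$, and then to the coordinate functions, we find that $q=0$ and $X=0$ almost everywhere in $Y_0$.

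The coefficients therefore agree on the connected open set $W\cup Y_0$, which contains $x_*\notin W$. This contradicts the definition of $W$. Hence $W=\Ni$, and Theorems \ref{thm_main} and \ref{thm_schr} are proved. \qed

\appendix
\section{From local Cauchy data to Green operators}
\label{sec_app}

Attaching an exterior region to the measured set is a standard reduction, see for instance \cite{OA1}. Since our coefficients are allowed to jump, no boundary determination is needed. We do have to arrange that the extended operators are invertible. From Section \ref{sec_product} we use only interior regularity and Proposition \ref{prop_holder}.

\begin{prop}\label{prop_app}
Assume the hypotheses of Theorem \ref{thm_main} or \ref{thm_schr}. There are a compact connected smooth Riemannian manifold $N\supset M$ with boundary, a ball $E\Subset\Ni\setminus M$, and bounded extensions of the coefficients which agree on $N\setminus M$, such that both operators $L_j:\mathcal D\to L^2(N)$ are invertible. Their inverses satisfy $\cG_1f=\cG_2f$ in $E$ for all $f\in C_0^\infty(E)$. The vector fields are extended by zero.
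\end{prop}

\begin{proof}
Extend $(M,g)$ smoothly across $\p M$, and let $(x',x_n)$ be boundary normal coordinates with $x_n>0$ outside $M$. Take a small nonzero $b\in C_0^\infty(\Gamma)$ with $b\ge0$, and let $N=M\cup\{0\le x_n\le b(x')\}$. Fix a ball $E\Subset\Ni\setminus M$, and extend all the coefficients by zero.

\textit{Step 1. Invertibility.}
For both choices of $\mathcal B$, the operator $(-\Delta_g)^m:\mathcal D\to L^2(N)$ is an isomorphism. So $L_j+q_0$ is Fredholm of index zero for every $q_0\in L^\infty(E)$, extended by zero. The set of $q_0$ for which it is invertible is open. We claim that it is dense.

In a given nonempty open subset of $L^\infty(E)$, choose $q_0$ which minimizes the dimension of the kernel of $L=L_j+q_0$. Suppose that this kernel contains some $u\ne0$. Then there is $0\ne v\in L^2(N)$ with $\int vLw\,dV_g=0$ for all $w\in\mathcal D$, and so $L^tv=0$. The functions $u,v$ are continuous in $\Ni$, and neither vanishes on a nonempty open set. Hence $\eta=\overline{uv}\,1_E$ satisfies $\int\eta uv\,dV_g>0$.

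Write $\mathcal D=\ker L\oplus\mathcal D'$ with $\mathcal D'$ closed, so that $L$ is bounded below on $\mathcal D'$. For small $z\ne0$ the projection $\ker(L+z\eta)\to\ker L$ is then injective, and by minimality it is onto. So there is $w_z\in\mathcal D'$ with $(L+z\eta)(u+w_z)=0$, and $w_z=\cO(z)$. Pairing with $v$ gives $\int\eta(u+w_z)v\,dV_g=0$, which is impossible for small $z$. This proves the claim.

Two open dense sets intersect, so a single $q_0$ makes both operators invertible. We add it to both potentials.

\textit{Step 2. Equality of the Green operators in $E$.}
Let $f\in C_0^\infty(E)$ and $u_1=\cG_1f$. Then $L_1u_1=0$ in $\Mi$, and the data $\mathcal Bu_1$ on $\p M$ are supported in $\supp b\subset\Gamma$. By hypothesis there is $u_2\in H^{2m-1}(\Mi)$ with $L_2u_2=0$, $\supp(\mathcal Bu_2)\subset\Gamma$, and $\gamma u_2=\gamma u_1$ on $\Gamma$.

The difference $w=u_2-u_1$ satisfies $\mathcal Bw=0$ on $\p M$ and $\Delta_g^mw\in L^2(M)$, so $w\in H^{2m}(\Mi)$ by elliptic regularity. Since $\gamma w=0$ on $\Gamma$, all derivatives of $w$ of order less than $2m$ have zero trace on $\Gamma$. Hence the extension of $w$ by zero belongs to $\mathcal D$. We have $L_2(u_1+w)=f$ in $\Mi$, and also in $\Ni\setminus M$, where $L_1=L_2$. Thus $\cG_2f=u_1+w$, and this equals $\cG_1f$ in $E$.
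\end{proof}

\end{document}
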